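\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repeatMain}{Theorem \ref*{thm:main}}
\newtheorem*{repeatSharp}{Theorem \ref*{thm:sharp}}
\newtheorem*{repeatNorm}{Theorem \ref*{thm:norm}}
\newtheorem*{repeatRedraw}{Theorem \ref*{thm:redraw}}
\numberwithin{equation}{section}

\newcommand{\ac}{\operatorname{ac}}

\title{The Crossing Number and Wrapping Number of Satellite Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $K$ is a satellite knot with companion $C$ and wrapping number $w$, then $c(K)\geq \frac14w^2\kappa(C)\geq\frac14w^2(2g(C)-1)$, where $\kappa(C)$ is a form of the asymptotic crossing number of Freedman and He. The exponent of $w$ is optimal, and for every companion the coefficient $\frac14\kappa(C)$ is optimal to within a factor of four. The proof redraws a diagram of $K$, without adding crossings, as a link in the same solid torus with winding number at least $w/2-1$. Up to a factor of four, this reduces the wrapping number conjecture in Problem 1.2 of the K3 Problem List to the corresponding statement about winding numbers.
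\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $C$ be a non-trivial knot in $S^3$ and let $V$ be a solid torus with core $C$. A knot $K$ in $V$ is a \emph{satellite} with companion $C$ if it is neither a core of $V$ nor contained in a ball in $V$. There are two ways to measure how often $K$ goes around $V$. The \emph{wrapping number} $w$ is the least number of points in which $K$ meets a meridian disc, and the \emph{winding number} $v$ is the absolute value of its algebraic intersection number with such a disc. Thus $w\geq1$, $0\leq v\leq w$, and $w-v$ is even.

A diagram of $K$ that follows a diagram of $C$ has at least $w^2c(C)$ crossings. Problem 1.2 of the K3 list \cite{K3}, which goes back to Problem 1.67 of \cite{Kirby}, asks whether every diagram of $K$ needs this many, or failing that whether $c(K)\geq c(C)$.

The quadratic inequality is known for certain Whitehead doubles and cables of adequate knots \cite{KL,KM}, and for certain highly twisted satellites \cite{BM}. For adequate companions, Jim\'enez Pascual \cite{JP} gives a bound that is quadratic in the degree of the Jones polynomial of the pattern in the solid torus. That degree can be smaller than $w$ \cite{Ren}.

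For arbitrary companions, quadratic growth is known in the winding number. It is convenient to put
\[
\kappa(C)=\inf_J \frac{c(J)}{v(J)^2},
\]
where $J$ ranges over the knots in $V$ with winding number $v(J)\geq1$. Freedman and He \cite{FH} defined the \emph{asymptotic crossing number} $\ac(C)$ in the same way, but using two disjoint knots in $V$, counting only the crossings of the first over the second, and dividing by the product of their winding numbers. They proved that $\ac(C)\geq 2g(C)-1$, where $g$ is the genus \cite[Theorem 4.1]{FH}, and conjectured that $\ac(C)=c(C)$. Taking the second knot to be a blackboard push-off of the first gives
\begin{equation}\label{eq:FH}
2g(C)-1\leq \ac(C)\leq\kappa(C)\leq c(C).
\end{equation}
The resulting bound $c(K)\geq v^2(2g(C)-1)$ says nothing about a satellite with winding number zero, however large $w$ may be.

Two bounds apply to all patterns. Lackenby \cite{LackSat} proved that $c(K)\geq10^{-13}c(C)$, which does not grow with $w$. Ketchell \cite{Ketchell} recently proved that $c(K)\geq\frac25(w^2c(C))^{1/11}$, which grows like $w^{2/11}$. In this paper we obtain the full quadratic growth in the wrapping number.

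\begin{theorem}\label{thm:main}
If $K$ is a satellite knot with companion $C$, wrapping number $w$ and winding number $v$, then
\[
c(K)\geq\frac{(w+v)^2}{4}\,\kappa(C)\geq\frac{(w+v)^2}{4}\,(2g(C)-1).
\]
\end{theorem}

When $v=w$ this is the bound of Freedman and He. At the other extreme, when $v=0$, only a factor of four is lost. The invariant $\kappa(C)$ is not an artefact of the proof, since it is within that factor of the best possible coefficient.

\begin{theorem}\label{thm:sharp}
For every non-trivial knot $C$,
\[
\frac14\,\kappa(C)\leq\inf_K\frac{c(K)}{w(K)^2}\leq\kappa(C),
\]
where $K$ ranges over the satellites with companion $C$. Moreover, if $c(K)\geq\lambda v(K)^2c(C)$ for all such $K$ and some $\lambda>0$, then $c(K)\geq\frac14\lambda w(K)^2c(C)$ for all such $K$.
\end{theorem}

We do not prove that $\kappa(C)$ is comparable to $c(C)$ for all knots, so Problem 1.2 is not settled here, even up to a constant. What we show is that, up to a factor of four, nothing is left in it beyond the winding number question of Freedman and He. For closures of positive or homogeneous braids, \eqref{eq:FH} is already enough to give $c(K)\geq\frac1{16}w^2c(C)$ for every pattern.

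For many patterns the factor of four can almost be removed. Call a connected, orientable, properly embedded, non-separating surface in $V$ a \emph{cutting surface}. For a link or graph $\Gamma$ in the interior of $V$ and an integer $t\geq0$, put
\[
f_t(\Gamma)=\min_S\bigl(|S\cap\Gamma|-t\chi(S)\bigr),
\]
where $S$ ranges over the cutting surfaces that are transverse to $\Gamma$ and miss its vertices. The number $x=f_1(K)$ is the Thurston norm in $V\setminus K$ of the class of a punctured meridian disc. Baker and Motegi \cite{BM} use this norm to estimate crossing numbers in twist families.

\begin{theorem}\label{thm:norm}
If $K$ is a satellite knot with companion $C$ and $x=f_1(K)$, then
\[
c(K)\geq x^2\kappa(C).
\]
In particular, $c(K)\geq(w-1)^2\kappa(C)$ if some punctured meridian disc is norm-minimising.
\end{theorem}

All three theorems come from the following statement about diagrams.

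\begin{theorem}\label{thm:redraw}
Let $L$ be a link in $V$ that has a connected reduced diagram with $n\geq1$ crossings, and let $t\geq0$ be even. If $f_t(L)\geq d\geq1$, then $V$ contains an oriented link with crossing number at most $n$ and winding number at least $d$.
\end{theorem}

For example, if $K$ is a satellite then $V$ contains a link with crossing number at most $c(K)$ and winding number at least $(w+v)/2-1$. This follows from Lemma \ref{lem:values} below with $t=2\lfloor(w-v)/4\rfloor$.

Our starting point is taken from Lackenby's work on composite and satellite knots \cite{LackComp,LackSat}. We put $\partial V$ into normal form with respect to a decomposition of $S^3$ built from the diagram, and look at the parts of $V$ that do not lie between parallel pieces of $\partial V$. In those papers such parts are used once to draw a new curve, at the cost of a large constant factor. We need a construction that costs nothing, because we will repeat it about $w/4$ times.

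In normal position, $V$ is a thickened $2$-complex. Each edge of the diagram runs either through the middle of a sheet or along a free edge of the complex. Over an edge of the first kind the complex has no triple line, and over an edge of the second kind it has at most one. We erase the free edges and draw the triple lines in the space they leave. We call this \emph{erosion}. It produces a graph in $V$, and it turns out to create no new crossings.

An Euler characteristic count shows that erosion may cost a meridian disc two points of intersection with the graph, but that it gives at least two to a surface of positive genus. The surfaces of positive genus are what allow the winding number to be small, since they can tube around the clasps of the pattern. After enough rounds, every cutting surface meets the graph about $w/2$ times or more. The max-flow min-cut theorem then finds a link of large winding number inside the graph.

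In Section \ref{sec:graphs} we describe the graphs that arise and explain how to extract links from them. In Section \ref{sec:torus} we position the torus. In Section \ref{sec:erosion} we define erosion and prove Theorem \ref{thm:redraw}. In Section \ref{sec:bounds} we deduce the other three theorems, and in Section \ref{sec:supplementary} we record two consequences in terms of $c(C)$.

\section{Cutting surfaces and admissible graphs}\label{sec:graphs}

We work in the piecewise linear category. Throughout, $V$ is a solid torus in $S^3$ whose core has the non-trivial knot type $C$, and $T=\partial V$.

\subsection{Cutting surfaces}

A cutting surface is met exactly once by some closed curve, so it represents a generator of $H_2(V,T)$, and its boundary is homologous in $T$ to a meridian. Conversely, a connected orientable surface in $V$ whose boundary is non-zero in $H_1(T)$ is a cutting surface.

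\begin{lemma}\label{lem:values}
If $K$ is a knot in $V$ with wrapping number $w$ and winding number $v$, then $f_t(K)\geq\min(w-t,\,v+t)$.
\end{lemma}

\begin{proof}
Let $S$ be a cutting surface. If $\chi(S)=1$ then $S$ is a meridian disc, so $|S\cap K|\geq w$. If $\chi(S)=0$ then $S$ is an annulus with one meridional and one trivial boundary curve. Capping off the latter near $T$ gives a meridian disc, so again $|S\cap K|\geq w$. If $\chi(S)\leq-1$ we use $|S\cap K|\geq v$.
\end{proof}

Parts of a graph that lie in a ball can be discarded, in the following sense.

\begin{lemma}\label{lem:ball}
Suppose that graphs $\Gamma$ and $\Gamma_0$ agree outside a ball $Z$ in the interior of $V$, and that $\Gamma_0\cap Z$ is empty or is the cone in $Z$ on finitely many points of $\partial Z$. Then $f_t(\Gamma_0)\geq f_t(\Gamma)$ for all $t$.
\end{lemma}

\begin{proof}
Let $S$ be a cutting surface transverse to $\Gamma_0$. We may take the cone point to lie off $S$. Some homeomorphism of $V$ preserves $\Gamma_0$ and shrinks $Z$ into a neighbourhood of the cone point that misses $S$. The preimage of $S$ misses $Z$, so it meets $\Gamma$ in $|S\cap\Gamma_0|$ points.
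\end{proof}

To \emph{prune} a graph is to delete vertices of valence zero or one, with their edges, until none remain. By Lemma \ref{lem:ball}, pruning does not decrease $f_t$.

\subsection{Posts, walls and cells}

Fix a link $L$ in $V$ and a connected reduced diagram of $L$ on $S^2$ with $n\geq1$ crossings. Write $S^3$ as the union of $M=S^2\times[0,1]$ and two balls, with $L$ in the interior of $M$ and projecting to the diagram.

The dual graph of the diagram divides $S^2$ into $n$ quadrilaterals, one around each crossing. They are embedded, because the four regions at a crossing of a reduced diagram are distinct. The products with $[0,1]$ of the vertices, edges and quadrilaterals will be called \emph{posts}, \emph{walls} and \emph{cells}. A cell is a ball, and its boundary consists of four walls, a \emph{floor} and a \emph{ceiling}. This decomposition stays fixed until Theorem \ref{thm:redraw} has been proved.

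\begin{definition}
A \emph{star} in a cell $B$ is the cone in $B$ on two, three or four points of $\partial B$. A \emph{layered pair} is a pair of arcs in $B$ separated by a properly embedded disc whose boundary lies in the walls and meets each post once, such that each arc is unknotted in its half of $B$.

A graph $\Gamma$ in the interior of $M$ is \emph{admissible} if it misses the posts, meets each wall transversely in at most one point, and meets each cell in a star, a layered pair, or the empty set.
\end{definition}

We place a vertex at the centre of each star and on each arc of a layered pair, so that every edge of $\Gamma$ crosses exactly one wall. The link $L$ is admissible. If we delete some edges of an admissible graph and then prune, the result is admissible.

Up to isotopy fixing $\partial B$, a star is determined by its endpoints. A layered pair is determined by its endpoints and by which two of them lie above the separating disc. So after an isotopy inside the cells, each star projects to an embedded tree and each layered pair projects to two arcs with at most one crossing. An admissible graph therefore has a diagram with at most $n$ crossings.

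\subsection{From graphs to links}

\begin{lemma}\label{lem:flow}
If $\Gamma$ is an admissible graph in $V$ with $f_0(\Gamma)\geq d\geq1$, then $V$ contains an oriented link with crossing number at most $n$ and winding number at least $d$.
\end{lemma}

\begin{proof}
Orient the edges of $\Gamma$, and let $\phi$ generate $H^1(V;\mathbb Z)$. Consider the problem of maximising $\phi(z)$ over the real $1$-cycles $z=\sum z_ee$ of $\Gamma$ with all $|z_e|\leq1$. The dual linear program is to minimise $\sum|b_e|$ over the $1$-cochains $b$ representing $\phi|_\Gamma$. The incidence matrix of a directed graph is totally unimodular, so the common optimal value is attained by an integral $z$ and an integral $b$ \cite[Chapter 19]{Schrijver}.

Map $\Gamma$ to $S^1$ by sending the vertices to a base point and winding each edge $e$ monotonically $b_e$ times around. This extends to a map $V\to S^1$ representing $\phi$. The preimage of a generic point is a surface dual to $\phi$ that meets $\Gamma$ in $\sum|b_e|$ points. One of its components is a cutting surface, so $\phi(z)=\sum|b_e|\geq d$.

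The edges with $z_e=\pm1$ form an oriented subgraph with as many edges entering each vertex as leaving it. In a small ball around each four-valent vertex, smooth it compatibly with the orientations and without adding a crossing to the diagram. This gives the required link.
\end{proof}

The rest of the work is to prove the following.

\begin{proposition}\label{prop:step}
Let $t\geq0$ and $d\geq1$ be integers. Suppose that $V$ contains an admissible graph $\Gamma$ with $f_{t+2}(\Gamma)\geq d$. Then some solid torus isotopic to $V$ contains an admissible graph $\Gamma'$ with $f_t(\Gamma')\geq d$.
\end{proposition}

\section{Positioning the torus}\label{sec:torus}

\subsection{Two minimal choices}

Among all admissible graphs in $V$ with $f_{t+2}\geq d$, choose $\Gamma$ to have the fewest edges. Since a disc has Euler characteristic one,
\begin{equation}\label{eq:three}
\text{every meridian disc of $V$ meets $\Gamma$ at least $d+t+2\geq3$ times.}
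\end{equation}
We are about to move $V$, so we take this minimum over all solid tori isotopic to $V$ as well.

\begin{lemma}\label{lem:disc}
Let $E$ be a disc with $E\cap T=\partial E$ that meets $\Gamma$ transversely in $k\leq2$ points. Then $\partial E$ bounds a disc $E'$ in $T$, and $E\cup E'$ bounds a ball $Z$ whose interior misses $T$. Moreover $k\neq1$, and if $k=0$ then $Z$ misses $\Gamma$.
\end{lemma}

\begin{proof}
If $E$ lies outside $V$ then $k=0$, and the claims hold because the exterior of a non-trivial knot is irreducible and has incompressible boundary. Otherwise $E\subseteq V$. It is not a meridian disc, by \eqref{eq:three}, so it cuts off a ball $Z$ from $V$.

Suppose that $k\leq1$ and that $Z$ meets $\Gamma$, as it must if $k=1$. Delete $\Gamma\cap Z$. If we enlarge $Z$ slightly across $E$ and push it off $T$, it meets the remaining graph in the empty set or a cone on one point. After pruning we have an admissible graph with fewer edges, and by Lemma \ref{lem:ball} we have not decreased $f_{t+2}$. This contradicts the choice of $\Gamma$.
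\end{proof}

Now isotope $V$, keeping $\Gamma$ fixed, so that $T$ lies in the interior of $M$ and is transverse to the posts and walls. Among all such positions, choose one that minimises the number of points in which $T$ meets the posts. Subject to this, minimise the number of closed curves in which $T$ meets the individual walls.

A \emph{bigon} in a cell $B$ is a disc $\Delta\subseteq B\setminus\Gamma$ that meets $\partial B$ in an arc of a post, with the rest of $\partial\Delta$ lying in $T$. We allow the interior of $\Delta$ to meet $T$ transversely.

\begin{lemma}\label{lem:normal}
The torus $T$ meets each wall only in arcs. For each cell $B$, the surface $T\cap B$ is incompressible in $B\setminus\Gamma$, has no closed component, and has no bigon.
\end{lemma}

\begin{proof}
An innermost closed curve in a wall bounds a disc $E$ in that wall which meets $\Gamma$ at most once. By Lemma \ref{lem:disc}, $E$ misses $\Gamma$, and we can isotope $E'$ across $Z$ to a push-off of $E$. This removes the curve and creates no new intersections, which contradicts minimality.

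Suppose that $E$ is a compressing disc for $T\cap B$ in $B\setminus\Gamma$. The disc $E'$ is not contained in $B$, so it meets a wall, and therefore a post. Isotoping $E'$ across $Z$ to $E$ again contradicts minimality. Since $\pi_1(B\setminus\Gamma)$ is free, it follows that $T$ is not contained in $B$.

Finally, suppose that there is a bigon. By incompressibility we may remove the closed curves in which its interior meets $T$. An outermost remaining arc, if there is one, cuts off a smaller bigon. So there is a bigon whose interior misses $T$, and isotoping $T$ across it removes two intersections with a post.
\end{proof}

\subsection{Curves on the boundary of a cell}

An arc of $T$ in a wall is \emph{level} if it joins the two posts, and \emph{returning} otherwise. A returning arc cuts off a \emph{half-disc} from the wall.

A curve $c$ of $T\cap\partial B$ divides the sphere $\partial B$ into two discs, which we call its \emph{sides}. A \emph{chord} of $c$ is an arc of a post that meets $c$ exactly in its endpoints. A chord cuts one of the sides of $c$ into two discs.

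\begin{corollary}\label{cor:chord}
Each of the two discs into which a chord cuts a side contains a point of $\Gamma$. Each half-disc contains a point of $\Gamma$.
\end{corollary}

\begin{proof}
Otherwise we could push the disc in question into the cell to obtain a bigon.
\end{proof}

So a wall that misses $\Gamma$ contains only level arcs. In a wall that meets $\Gamma$, the returning arcs all end on the same post and are nested around the point of $\Gamma$.

\begin{lemma}\label{lem:chain}
Let $E$ be a side of a curve of $T\cap\partial B$. Suppose that $E$ misses the floor and ceiling, and meets each post in at most one arc. Then $E$ runs through a sequence of distinct consecutive walls, meeting the first and last in half-discs and crossing the others in strips.
\end{lemma}

\begin{proof}
The posts cut $E$ into pieces, each of which meets them in one arc or two. The pieces are therefore half-discs and strips, and as $E$ is a disc they form a chain with a half-disc at each end. A wall containing a strip contains no other piece, because the strip uses the arcs on both its posts. A wall cannot contain two of the half-discs, because both would contain its point of $\Gamma$.
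\end{proof}

\subsection{The torus meets the cells in discs}

Incompressibility does not rule out tubes of $T$ that enclose two strands of $\Gamma$. These are excluded by \eqref{eq:three} and the choice of $\Gamma$.

\begin{proposition}\label{prop:discs}
For each cell $B$, every component of $T\cap B$ is a disc.
\end{proposition}

\begin{proof}
Suppose not.

\smallskip
\textbf{Claim 1:} Some component $F_0$ of $T\cap B$ is an annulus with the following property. Its boundary curves $c$ and $c'$ cut $\partial B$ into two discs $D$ and $D'$, each containing two points of $\Gamma$, and an annulus $A$ that is parallel to $F_0$ in $B\setminus\Gamma$.

\textbf{Proof of claim 1:} Cut $B$ along the disc components of $T\cap B$. Let $P$ be one of the resulting balls that contains further components, and let $F$ be their union. An innermost curve of $\partial F$ in $\partial P$ cannot bound a disc missing $\Gamma$, by incompressibility. It cannot bound a disc meeting $\Gamma$ once, by Lemma \ref{lem:disc}. Hence $\partial P$ contains four points of $\Gamma$, and $\partial F$ cuts $\partial P$ into some annuli and two \emph{end discs}, each containing two of the points. The balls that were cut away from $P$ miss $\Gamma$.

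If $\Gamma\cap P$ is a star, choose an arc in it joining the two end discs. If it is a layered pair, choose either arc. Let $Q$ be a disc in $P$ bounded by the chosen arc and an arc in $\partial P$, and otherwise disjoint from $\Gamma$. Take $Q$ to meet $F$ in as few components as possible.

The disc $Q$ does meet $F$. This is clear if the chosen arc joins the two end discs. If instead both its ends lie in one end disc and $Q$ misses $F$, then the frontier of a neighbourhood of $Q$ gives a compression of $F$.

By the usual innermost disc and outermost arc exchanges, $Q\cap F$ consists of arcs that are essential in $F$. An outermost one $\alpha$ cuts off from $Q$ a disc $\Delta$ bounded by $\alpha$ and an arc $\beta$ in $\partial P\setminus\Gamma$. Suppose that $\beta$ cuts off, from its component of $\partial P\setminus\partial F$, a disc containing at most one point of $\Gamma$. The union of that disc with $\Delta$ contradicts incompressibility if there is no such point, and contradicts Lemma \ref{lem:disc} if there is one. So $\beta$ is a spanning arc of one of the annuli.

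Cutting this annulus along $\beta$ and attaching two copies of $\Delta$ gives a disc with boundary in $F$. By incompressibility this boundary bounds a disc in $F$, so the component $F_0$ containing $\alpha$ is an annulus. The two discs together bound a ball in $P$. The ball misses $\Gamma$, because every component of $\Gamma\cap P$ reaches $\partial P$. Thus $F_0$ is parallel to the annulus in $\partial P$, and hence to the corresponding annulus $A$ in $\partial B$. $\square$

\smallskip
\textbf{Claim 2:} The disc $D$ is the union of two half-discs in adjacent walls.

\textbf{Proof of claim 2:} No arc of a post spans $A$, since the product region would then contain a bigon. No arc of a post in $A$ has both ends on $c$, or both on $c'$, by Corollary \ref{cor:chord}. So wherever a post crosses $c\cup c'$, it continues in $A$ all the way to the floor or ceiling.

In particular $A$ contains one of these faces, so at least one of $D$ and $D'$ contains neither. A post that meets this disc leaves it both upwards and downwards, so $A$ contains both faces. It follows that each post meets $D\cup D'$ in at most one arc, and Lemma \ref{lem:chain} applies to $D$ and $D'$.

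The two points of $\Gamma$ in $D$ lie in its two half-discs. If $D$ crossed a wall in a strip, the point of $\Gamma$ in that wall would lie in a half-disc of $D'$. One of the posts of that wall would then meet both $D$ and $D'$, which is impossible. $\square$

\smallskip
The curves of $T$ in $D$ are made of returning arcs, so they are concentric around both points of $\Gamma\cap D$. Let $E\subseteq D$ be the disc bounded by the innermost one, which may be $c$. By Lemma \ref{lem:disc}, $E$ cuts off a ball $Z$ from $V$.

The two points of $\Gamma\cap E$ are not the ends of one arc of a layered pair. If they were, $c$ would be isotopic in $\partial B\setminus\Gamma$ to the boundary of the separating disc, whereas the incompressible annulus $F_0$ is $\pi_1$-injective in $B\setminus\Gamma$. So every component of $\Gamma\cap B$ meets $E$.

Let $\gamma$ be an arc in $E$ that joins the two points and crosses the post once. Form $\Gamma_0$ from $\Gamma$ by replacing $\Gamma\cap Z$ with $\gamma$, pushed slightly into $B$. By Lemma \ref{lem:ball}, applied to a slight enlargement of $Z$ across $E$, we have $f_{t+2}(\Gamma_0)\geq d$. In each cell other than $B$ we have only deleted whole components of the intersection with $\Gamma$. There are two possibilities for $B$.

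If $Z$ lies on the same side of $E$ as $B$, it contains $\Gamma\cap B$. Then $\Gamma_0\cap B$ is a single unknotted arc, and the edges through the other two walls of $B$ have been deleted.

If $Z$ lies on the other side, the two edges through $E$ have been deleted, and $\Gamma_0\cap B$ is $\Gamma\cap B$ with two of its ends joined by $\gamma$. When $\Gamma\cap B$ is a layered pair, this is an arc with at most one crossing, so it is unknotted. When $\Gamma\cap B$ is a star, it is an unknotted arc with a loop attached. The loop bounds a disc in $B$ whose interior misses $\Gamma_0$, and by incompressibility we can choose this disc to miss $T$. Lemma \ref{lem:ball} then allows us to delete the loop.

In every case we obtain an admissible graph with $f_{t+2}\geq d$ and fewer edges than $\Gamma$. This is a contradiction.
\end{proof}

\section{Erosion}\label{sec:erosion}

We keep $\Gamma$ and $V$ as in Section \ref{sec:torus}.

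\subsection{The new graph}

The arcs of $T$ cut each wall into discs, which we call \emph{regions}. The \emph{valence} $\operatorname{val}(R)$ of a region is the number of arcs of posts in its boundary. Let $m(R)$ be the number of points of $\Gamma$ in $R$, and put
\begin{equation}\label{eq:new}
m'(R)=m(R)+\operatorname{val}(R)-2.
\end{equation}
By Corollary \ref{cor:chord} there are three kinds of wall.
\begin{itemize}
\item If the wall misses $\Gamma$, every region has valence two and $m'=0$.
\item If the wall meets $\Gamma$ and has no returning arcs, every region has valence two. The region containing the point of $\Gamma$ has $m'=1$, and the others have $m'=0$.
\item If the wall has returning arcs, the innermost half-disc has valence one and contains the point of $\Gamma$. The region just outside the outermost returning arc has valence three and $m'=1$. All remaining regions have valence two. So $m'=0$ on every region but one.
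\end{itemize}
Thus $m'$ takes only the values $0$ and $1$, and each wall has at most one region with $m'=1$. We call this its \emph{central region}. The central region lies inside no half-disc, and no level arc separates it from the point of $\Gamma$.

By Proposition \ref{prop:discs}, $T$ cuts each cell into balls. We call those that lie in $V$ \emph{pieces}. The manifold $V^\circ=V\cap M$ is $V$ with at most two open balls removed, and it has a handle structure. The $0$-handles are the pieces, the $1$-handles are the thickened regions in $V$, and the $2$-handles are the thickened arcs in which $V$ meets the posts. The $2$-handles run $\operatorname{val}(R)$ times over the $1$-handle of $R$. The graph $\Gamma$ misses the $2$-handles and runs $m(R)$ times along that $1$-handle.

Let $W$ be the spine of $V^\circ$ given by this handle structure. It has a vertex in each piece, an edge through each region in $V$, and a $2$-cell transverse to each arc of a post in $V$.

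\begin{definition}
The \emph{erosion} $\Gamma^*$ of $\Gamma$ is the union of the edges of $W$ that pass through central regions. We write $\Gamma'$ for the result of pruning $\Gamma^*$.
\end{definition}

The graph $\Gamma^*$ meets each wall at most once, and only meets walls that $\Gamma$ meets. We call its intersections with the walls \emph{new points}, and those of $\Gamma$ \emph{old points}. In each piece, $\Gamma^*$ is the cone on the new points in the boundary of that piece.

\subsection{The effect on the crossings}

\begin{lemma}\label{lem:admissible}
The graph $\Gamma'$ is admissible.
\end{lemma}

\begin{proof}
Let $B$ be a cell. Each component of $\Gamma'\cap B$ is a cone on at least two points in a piece. Since $B$ is obtained from that piece by attaching balls along discs that miss the cone, the component is a star in $B$. So we need only consider the case where $\Gamma'\cap B$ consists of two arcs in different pieces.

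In this case each wall of $B$ has both an old point and a new point. Some disc of $T\cap B$ separates the two pieces, and each arc is unknotted in its half of $B$. The boundary $c$ of this disc has two new points on each side. It suffices to show that $c$ is isotopic, in the complement of the new points, to a curve in the walls that meets each post once.

Since $c$ bounds a disc in $B\setminus\Gamma$, it has either two old points on each side or all four on one side.

\smallskip
\textbf{Case 1: each side of $c$ contains two old points.} Cut a wall of $B$ along $c$ alone, and let $R$ be the part containing the new point. Let $E$ be the side of $c$ that contains $R$.

Suppose that $c$ has level arcs both above and below the old point in this wall. Then every arc of a post in $\partial R$ is a chord of $c$. If $c$ has no returning arcs in the wall, there are two such chords and $R$ contains the old point. If it has returning arcs, there are three such chords. The chords cut off from $E$ disjoint discs lying outside $R$, and each of these contains an old point by Corollary \ref{cor:chord}. Either way $E$ contains at least three old points, which is a contradiction.

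So in each wall we can join the new point to the floor or ceiling by an arc that misses $c$ and the posts. As $c$ has two new points on each side, it separates the floor from the ceiling, and exactly two of the arcs lead to the ceiling. Then $c$ is isotopic, in the complement of the new points, to the boundary of a regular neighbourhood of the ceiling together with these two arcs. That curve meets each post once.

\smallskip
\textbf{Case 2: one side $E$ of $c$ contains all four old points.} By Corollary \ref{cor:chord} there are no chords in the other side, so $c$ meets each post at most twice. If $c$ separates the floor from the ceiling then it meets each post once, and we are done.

Otherwise, each post meets $c$ twice or not at all. Some post meets it twice, and the resulting chord lies in $E$. So $E$ misses the floor and ceiling, and meets each post in at most one arc. Since $E$ contains all four old points, Lemma \ref{lem:chain} shows that it meets two walls in half-discs and crosses the other two in strips containing their old points.

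The new points in the first two walls lie outside $E$. The other two lie in the strips, and are joined in $E$ by an arc that crosses one post. So $c$ is isotopic, in the complement of the new points, to the boundary of a regular neighbourhood of this arc. Sliding that curve across the floor gives a curve that meets each post once.
\end{proof}

\subsection{The effect on cutting surfaces}

\begin{lemma}\label{lem:euler}
We have $f_t(\Gamma')\geq f_{t+2}(\Gamma)$.
\end{lemma}

\begin{proof}
Pruning does not decrease $f_t$, so it suffices to prove this for $\Gamma^*$. Let $S$ be a cutting surface that is transverse to $\Gamma^*$ and misses its vertices. Without changing $S\cap\Gamma^*$, perturb $S$ to be transverse to $W$ and to miss the vertices of $W$.

Let $N$ be a thin regular neighbourhood of $W$, with the handle structure inherited from $W$. Then $S$ misses the $0$-handles of $N$, meets the $1$-handles in co-core discs, and meets the $2$-handles in thickened arcs and circles. An isotopy of embeddings into $V$ shrinks $V^\circ$ onto $N$, taking handles to handles. It carries $\Gamma$ to a graph $\Gamma_1\subseteq N$ that is isotopic to $\Gamma$ in $V$. This graph misses the $2$-handles and meets each co-core disc in the $1$-handle of $R$ in $m(R)$ points.

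Let $F$ be a component of $S\cap N$. Either $F$ is an annulus inside a $2$-handle, or it is made of co-core discs joined by bands. A disc in the $1$-handle of $R$ has $\operatorname{val}(R)$ ends of bands attached to it. Summing over the co-core discs in $F$, we get $\chi(F)=\sum(1-\frac12\operatorname{val}(R))$. By \eqref{eq:new},
\begin{equation}\label{eq:euler}
|F\cap\Gamma^*|=|F\cap\Gamma_1|-2\chi(F).
\end{equation}

It remains to choose $F$. The complement of $N$ in $V$ consists of a collar of $T$ and at most two balls. Let $T_1$ be the torus component of $\partial N$. Surger $S$ along every curve of $S\cap\partial N$ that is inessential in $\partial N$, innermost first, using discs close to $\partial N$. Each component $F$ of $S\cap N$ becomes a surface $\hat F\subseteq N$ with
\[
\chi(\hat F)\geq\chi(F)\qquad\text{and}\qquad\hat F\cap\Gamma_1=F\cap\Gamma_1.
\]

The surgered surface is homologous to $S$, so it has a component $S'$ that is a cutting surface. This is a connected subsurface of $S$ with some boundary curves capped off, and $\partial S'\subseteq\partial S$. Hence $\chi(S')\geq\chi(S)$. The curves $S'\cap T_1$ are essential in $T_1$, and their sum is homologous in the collar to $\partial S'$, so it is non-zero.

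We claim that some component $\hat F$ of $S'\cap N$ has boundary that is non-zero in $H_1(T_1)$ and has $\chi(\hat F)\geq\chi(S)$. If some component is a disc, take that one. Otherwise no part of $S'$ cut along $T_1$ is a disc, since the parts in the collar have an essential boundary curve. Each part then has Euler characteristic at least $\chi(S')$, and we may take any component of $S'\cap N$ whose boundary is non-zero.

Extending $\hat F$ straight across the collar gives a cutting surface. Using \eqref{eq:euler},
\begin{align*}
|S\cap\Gamma^*|-t\chi(S)&\geq|F\cap\Gamma_1|-2\chi(F)-t\chi(S)\\
&\geq|\hat F\cap\Gamma_1|-(t+2)\chi(\hat F)\ \geq\ f_{t+2}(\Gamma).\qedhere
\end{align*}
\end{proof}

Lemmas \ref{lem:admissible} and \ref{lem:euler} together prove Proposition \ref{prop:step}. We can now prove Theorem \ref{thm:redraw}.

\begin{repeatRedraw}
Let $L$ be a link in $V$ that has a connected reduced diagram with $n\geq1$ crossings, and let $t\geq0$ be even. If $f_t(L)\geq d\geq1$, then $V$ contains an oriented link with crossing number at most $n$ and winding number at least $d$.
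\end{repeatRedraw}

\begin{proof}
Build the posts, walls and cells from the given diagram, so that $L$ is admissible. Apply Proposition \ref{prop:step} a total of $t/2$ times. We obtain an admissible graph with $f_0\geq d$ in a solid torus isotopic to $V$. Lemma \ref{lem:flow} gives the link, and an ambient isotopy carries it back into $V$.
\end{proof}

\section{Bounding the crossing number of the satellite}\label{sec:bounds}

Theorem \ref{thm:redraw} produces a link, while $\kappa$ was defined using knots. This makes no difference.

\begin{lemma}\label{lem:links}
If $J$ is an oriented link in $V$ with winding number $d$, then $c(J)\geq d^2\kappa(C)$.
\end{lemma}

\begin{proof}
Assume that $d\geq1$. Take a minimal diagram of $J$, and fix arcs in $V$ that join its components into a connected set. Replace each component by $r$ blackboard parallels, and join these into one curve using $r-1$ extra crossings. Then band the resulting curves together along the fixed arcs, respecting orientations. We obtain a knot in $V$ with winding number $rd$ and at most $r^2c(J)+O(r)$ crossings. Let $r\to\infty$.
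\end{proof}

To remove the requirement that $t$ be even, we apply Theorem \ref{thm:redraw} to two parallel copies of the satellite.

\begin{proposition}\label{prop:general}
Let $K$ be a satellite knot with companion $C$, and let $s\geq0$ be an integer with $f_s(K)\geq0$. Then $c(K)\geq f_s(K)^2\kappa(C)$.
\end{proposition}

\begin{proof}
We may assume that $f_s(K)\geq1$. A minimal diagram of $K$ is connected and reduced. So is its blackboard $2$-parallel, which has $4c(K)$ crossings and represents a link $L=K_1\cup K_2$ in $V$. Each $K_i$ is isotopic to $K$ in $V$, so for every cutting surface $S$,
\[
|S\cap L|-2s\chi(S)=\sum_{i=1}^2\bigl(|S\cap K_i|-s\chi(S)\bigr)\geq2f_s(K).
\]
By Theorem \ref{thm:redraw} with $t=2s$, there is a link in $V$ with crossing number at most $4c(K)$ and winding number at least $2f_s(K)$. Lemma \ref{lem:links} gives $4c(K)\geq4f_s(K)^2\kappa(C)$.
\end{proof}

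\begin{repeatMain}
If $K$ is a satellite knot with companion $C$, wrapping number $w$ and winding number $v$, then
\[
c(K)\geq\frac{(w+v)^2}{4}\,\kappa(C)\geq\frac{(w+v)^2}{4}\,(2g(C)-1).
\]
\end{repeatMain}

\begin{proof}
The number $s=(w-v)/2$ is a non-negative integer, and $f_s(K)\geq(w+v)/2$ by Lemma \ref{lem:values}. Apply Proposition \ref{prop:general} and \eqref{eq:FH}.
\end{proof}

\begin{repeatSharp}
For every non-trivial knot $C$,
\[
\frac14\,\kappa(C)\leq\inf_K\frac{c(K)}{w(K)^2}\leq\kappa(C),
\]
where $K$ ranges over the satellites with companion $C$. Moreover, if $c(K)\geq\lambda v(K)^2c(C)$ for all such $K$ and some $\lambda>0$, then $c(K)\geq\frac14\lambda w(K)^2c(C)$ for all such $K$.
\end{repeatSharp}

\begin{proof}
The lower bound follows from Theorem \ref{thm:main}. Let $J$ be a knot in $V$ with winding number $d\geq1$, and let $r\geq2$. Joining up $r$ blackboard parallels of a minimal diagram of $J$ gives a satellite $K_r$ with
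\[
w(K_r)\geq v(K_r)=rd\qquad\text{and}\qquad c(K_r)\leq r^2c(J)+r-1.
\]
Letting $r\to\infty$ and taking the infimum over $J$ gives the upper bound. Under the final hypothesis, the same satellites show that $\kappa(C)\geq\lambda c(C)$, and Theorem \ref{thm:main} completes the proof.
\end{proof}

\begin{repeatNorm}
If $K$ is a satellite knot with companion $C$ and $x=f_1(K)$, then
\[
c(K)\geq x^2\kappa(C).
\]
In particular, $c(K)\geq(w-1)^2\kappa(C)$ if some punctured meridian disc is norm-minimising.
\end{repeatNorm}

\begin{proof}
Lemma \ref{lem:values} gives $x\geq0$, so Proposition \ref{prop:general} applies with $s=1$. If the minimum defining $f_1(K)$ is attained by a disc, then $x=w-1$.
\end{proof}

\section{Supplementary results}\label{sec:supplementary}

We finish with two consequences that are stated in terms of the crossing number of the companion.

A braid word is \emph{homogeneous} if every generator occurs in it, always with the same sign. Closures of homogeneous braids include all closures of positive braids, and so all torus knots, algebraic knots and Lorenz knots.

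\begin{corollary}\label{cor:homogeneous}
If $C$ is a non-trivial knot that is the closure of a homogeneous braid, then every satellite $K$ with companion $C$ satisfies
\[
c(K)\geq\frac{(w+v)^2}{16}\,c(C).
\]
In particular, $c(K)\geq c(C)$ whenever $w+v\geq4$.
\end{corollary}

\begin{proof}
Take a homogeneous word for $C$ with the least number $b$ of strands, and let $\ell$ be its length. If some generator occurred only once, we could remove that nugatory crossing and write the resulting connected sum as a homogeneous braid on $b-1$ strands. So $\ell\geq2(b-1)$.

By Stallings \cite{Stallings}, the surface obtained from Seifert's algorithm is a fibre, so it has minimal genus and $2g(C)-1=\ell-b$. Therefore $b\leq2g(C)+1$, and
\[
c(C)\leq\ell\leq4g(C)\leq4(2g(C)-1).
\]
Now apply Theorem \ref{thm:main}.
\end{proof}

For a general companion we can combine our bound with Lackenby's. This replaces the exponent $1/11$ in \cite{Ketchell} by $1/2$, although with a smaller constant.

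\begin{corollary}
Every satellite knot satisfies
\[
c(K)\geq10^{-7}\bigl(w^2c(C)(2g(C)-1)\bigr)^{1/2}.
\]
\end{corollary}

\begin{proof}
Multiply the inequality $c(K)\geq\frac14w^2(2g(C)-1)$ by the inequality $c(K)\geq10^{-13}c(C)$ of \cite[Theorem 1.1]{LackSat}, and take square roots.
\end{proof}

Since $w+v\geq2$, Theorem \ref{thm:main} also gives $c(K)\geq\kappa(C)$ for every satellite. So any knot with $\kappa(C)=c(C)$ satisfies the weaker conjecture $c(K)\geq c(C)$ for all patterns, including those of winding number zero.

Erosion controls the homology class of the link it produces, but not its link type. This is why $\kappa(C)$ appears in our bounds rather than $c(C)$. By Theorem \ref{thm:sharp}, an inequality $c(K)\geq\varepsilon w^2c(C)$ holds with a universal $\varepsilon>0$ if and only if $\kappa(C)/c(C)$ is bounded away from zero. We leave that question open, along with the question of whether the factor of four is needed.

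\end{document}
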